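\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\let\epsilon\varepsilon
\let\phi=\varphi

\begin{document}

\title{Nonanalytic volume functions and epsilon multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\section{Introduction}

This paper concerns the regularity of the volume function. For a divisor $D$ on a smooth complex projective variety $X$ of dimension $d$, the volume of $D$ is
$$
\vol(D)=\lim_{k\rightarrow\infty}\frac{h^0(X,kD)}{k^d/d!}.
$$
It extends to a continuous function on the real N\'eron--Severi space $N^1(X)$, which is positive exactly on the big cone. On the ample cone it is the polynomial $D^d$. Ein, Lazarsfeld, Musta\c t\u a, Nakamaye and Popa conjectured that the volume is always real analytic on a ``large'' open subset of the big cone (Conjecture 2.18 \cite{ELMNP}). The word large is informal there, and we take it to mean dense. We show that the conjecture is false, already in dimension three.

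Say that a function is \emph{nowhere $C^m$} on a nonempty open set $\Omega$ if it is not of class $C^m$ on any nonempty open subset of $\Omega$. Our main result is the following.

\begin{Theorem}\label{ThmInt} There exist a smooth complex projective threefold $X$ and a nonempty open subset $\Omega$ of its big cone such that the volume is nowhere $C^3$ on $\Omega$.
\end{Theorem}

This is a consequence of Proposition \ref{Alg} and Theorem \ref{Main}.

On a surface, the volume is piecewise polynomial for a locally finite decomposition of the big cone, by Bauer, K\"uronya and Szemberg \cite{BKS}. They also give a threefold whose volume is not locally polynomial, and K\"uronya, Lozovanu and Maclean \cite{KLM} give a volume function which is transcendental on an open set. These examples are given by analytic formulas. The volume is always $C^1$ on the big cone, by Boucksom, Favre and Jonsson \cite{BFJ} and Lazarsfeld and Musta\c t\u a \cite{LM}, and is locally $C^{1,1}$ there by Cao and Tosatti \cite{CT}. The closest earlier work is that of Filip, Lesieutre and Tosatti \cite{FLT}, who use hyperbolic geometry to find oscillation of the volume at the boundary of the big cone. We know of no earlier example whose singularities are dense in an open set.

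Taking products with projective spaces, we find exactly the dimensions in which the conjecture holds.

\begin{Corollary}\label{CorInt} The volume is real analytic on a dense open subset of the big cone of every smooth complex projective variety of dimension $d$ if and only if $d\le 2$.
\end{Corollary}

Our starting point is the method by which Cutkosky \cite{C} proves that the epsilon multiplicity
$$
\epsilon(I)=\lim_{k\rightarrow\infty}\frac{\lambda\left((I^k)^{\rm sat}/I^k\right)}{k^d/d!}
$$
of Ulrich and Validashti \cite{UV} is a limit. Here $I$ is an ideal in a $d$-dimensional local domain $(R,\mathfrak m)$ essentially of finite type over $\CC$, $(I^k)^{\rm sat}=I^k:\mathfrak m^{\infty}$, and $\lambda$ denotes length. He compactifies a blow up of $\Spec(R)$ and writes $\epsilon(I)$ as a difference $\vol(A+Z)-\vol(A)$, where $A$ is semiample and $Z$ is a large divisor supported over $\mathfrak m$. Fujita's approximation theorem \cite{F} then controls the first term. We use this comparison in the opposite direction, to carry the behavior of one singularity into the interior of a big cone.

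The singularity is a cusp of Tsuchihashi \cite{T}, whose dual complex is a closed hyperbolic surface. Divisors near the cusp correspond to piecewise linear functions on the cone over the hyperbolic plane. On a dense set of classes, the positive part of $A+Z$ is a convex function bent along disjoint closed geodesics. These functions come from Mess's work on flat spacetimes \cite{M}. We compare the two ways of approaching a geodesic by twisting around it, and find that they give different third order expansions of the volume. The same two approaches account for the corners of the length norm studied by McShane and Rivin \cite{MR}.

The result has a local form. If $I_1,\ldots,I_r$ are $\mathfrak m$-primary, then $\epsilon(I_1^{a_1}\cdots I_r^{a_r})$ is the usual multiplicity, and is a polynomial in the exponents. For general ideals we obtain the following statement, which is proven in Corollary \ref{Eps}.

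\begin{Corollary}\label{EpsInt} There exist a normal local domain $R$ of dimension three, essentially of finite type over $\CC$, and ideals $I_1,\ldots,I_r$ of $R$ such that $\epsilon(I_1^{a_1}\cdots I_r^{a_r})$ extends to a continuous homogeneous function on $\RR_{>0}^r$ which is nowhere $C^3$.
\end{Corollary}

In Section \ref{Exts}, we show that in higher dimension no birational hypothesis, such as rationality or general type, restores the conjecture.

\begin{Theorem}\label{BirInt} Suppose that $V$ is a smooth complex projective variety of dimension $d\ge 4$. Then there is a sequence of blow ups with smooth centers $X\rightarrow V$ such that the volume is nowhere $C^d$ on some nonempty open subset of the big cone of $X$.
\end{Theorem}

\section{Preliminaries}\label{Prep}

All varieties are over $\CC$. We use the basic properties of the volume from Section 2.2.C and Example 11.4.7 \cite{L}: it is a limit, it is continuous, homogeneous and invariant under birational pullback, it equals $D^d$ when $D$ is nef, and it does not decrease when an effective divisor is added.

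Let $N=\ZZ^3$, with dual lattice $M$ and quadratic form $q=x_1^2+x_2^2-3x_3^2$. Let $\mathcal K=\{q<0,\ x_3>0\}\subset N_{\RR}$, and let $\HH=\mathcal K\cap\{q=-1\}$ be the hyperbolic plane. Let $\Gamma$ be a torsion free subgroup of finite index in the stabilizer of $\mathcal K$ in $SO(N,q)$. Since $q$ has no nontrivial rational zero, $S=\HH/\Gamma$ is a closed orientable hyperbolic surface. No nonzero element of $M_{\RR}$ is fixed by $\Gamma$.

By a fan we mean a $\Gamma$-invariant fan of rational polyhedral cones, with support $\mathcal K\cup\{0\}$ and with finitely many orbits of cones. Its two dimensional cones are called walls. The domains of linearity of the function
$$
x\mapsto \min\{m(x)\mid m\in M,\ m>0\mbox{ on }\mathcal K\}
$$
form a fan. By equivariant star subdivisions we obtain a nonsingular fan $\Sigma$, and a $\Gamma$-invariant function $\phi>0$ on $\mathcal K$ which is integral linear on each cone of $\Sigma$ and strictly concave across each wall. After shrinking $\Gamma$, we may assume that $\Sigma$ induces a simplicial triangulation of $S$.

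We recall the construction of \cite{T}. The boundary of the toric variety of $\Sigma$ has an analytic neighborhood on which $\Gamma$ acts freely and properly discontinuously. The quotient $U$ contains a compact simple normal crossing divisor $E=\sum E_v$, where $v$ runs over the primitive generators of the rays of $\Sigma$ modulo $\Gamma$. Each $E_v$ is the complete toric surface of the star of $v$, and the double curves of $E$ correspond to the walls. The divisor $E$ contracts to an isolated normal singularity, whose complete local ring we denote by $\hat R$. The divisor $-\sum\phi(v)E_v$ is ample on $E$. So after replacing $\phi$ with a multiple, the contraction is the blow up of an ideal $\mathfrak a$ of finite colength, with $\mathfrak a\mathcal O_U=\mathcal O_U(-\sum\phi(v)E_v)$.

Let $\mathcal F$ be the space of functions $h:\mathcal K\rightarrow\RR$ which are linear on the cones of some fan, and are such that $h-h\circ g^{-1}$ is linear for all $g\in\Gamma$. The class of the cocycle $g\mapsto h-h\circ g^{-1}$ defines a linear map
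$$
\tau:\mathcal F\rightarrow H:=H^1(\Gamma,M_{\RR}).
$$
Its kernel is $\mathcal F_0\oplus M_{\RR}$, where $\mathcal F_0$ consists of the $\Gamma$-invariant functions. An element of $\mathcal F_0$ can be evaluated at a point of $S$, by restriction to $\HH$.

Suppose that $Y$ is a normal projective threefold with a point $y$ such that $\hat{\mathcal O}_{Y,y}\cong\hat R$. Blow up $\mathfrak a$, and then resolve the remaining singularities by blow ups over the singular locus of $Y\setminus\{y\}$. We obtain a smooth projective threefold $X$ and a morphism $\pi:X\rightarrow Y$. The formal neighborhood of $\pi^{-1}(y)$ in $X$ is that of $E$ in $U$, and we regard $E$ as a divisor on $X$.

Let $D\in N^1(X)$. There is a function $h$, linear on the cones of $\Sigma$ and unique modulo $M_{\RR}$, such that the toric divisor with coefficients $h(v)$ has the same degree as $D$ on every double curve. Indeed, these degrees prescribe the change of the linear part of $h$ across each wall. The conditions can be met on the star of each $v$, since $D|E_v$ is the class of a toric divisor, and so they can be met on the simply connected cone $\mathcal K$. Uniqueness shows that $h\in\mathcal F$. We write $r(D)\in\mathcal F/M_{\RR}$ for its class. It determines the numerical classes $D|E_v$, and these are nef if $h$ is convex.

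Every fan is refined by a nonsingular subdivision of $\Sigma$ which corresponds to a projective toroidal modification $X'\rightarrow X$, an isomorphism away from $E$ (Chapter II \cite{KKMS}). Let $\mathbf N$ be the direct limit of the spaces $N^1(X')$ under pullback. The intersection form, the volume and the map $r$ are all defined on $\mathbf N$. For $u\in\mathcal F_0$, let
$$
Z(u)=\sum u(v)E_v\in\mathbf N,
$$
computed on any $X'$ such that $u$ is linear on the cones of its fan. Then $r(Z(u))=u$, and $Z(u)$ is effective if $u\ge 0$. By construction, $X$ has an ample class of the form $A_0=\pi^*A_Y-Z(\phi)-F$, where $F$ is disjoint from $E$. Thus
\begin{equation}\label{eqA0}
r(A_0)=-\phi.
\end{equation}

\begin{Proposition}\label{Alg} There exists $(Y,y)$ as above such that $\tau r:N^1(X)\rightarrow H$ is onto. The same property then holds for any normal projective threefold $(Y',y')$ with a morphism to $(Y,y)$ which is \'etale at $y'$.
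\end{Proposition}

\begin{proof} Choose cocycles with values in $M$ whose classes form a basis of $H$. Since $\Gamma$ acts freely on the rays of $\Sigma$, each is the cocycle of a function $h_i\in\mathcal F$ which is integral linear on the cones of $\Sigma$: set $h_i(v)=0$ for one $v$ in each orbit, and extend by the cocycle. The characters given by the cocycle define a $\Gamma$-linearization of the toric line bundle of $h_i$, which therefore descends to $U$. Let $\hat X\rightarrow\Spec(\hat R)$ be the blow up of $\mathfrak a$. By GAGA and Grothendieck's existence theorem, we obtain a line bundle $\mathcal L_i$ on the regular scheme $\hat X$. The finite $\hat R$-module $H^0(\hat X,\mathcal L_i)$ is invertible on the punctured spectrum.

A complete normal isolated singularity is the completion of a local ring of a variety (Theorem 3.8 \cite{A}). A finite module over the completion which is locally free on the punctured spectrum is extended from the Henselization (Th\'eor\`eme 3 \cite{E}). Passing to an \'etale neighborhood and taking a normal projective closure, we obtain $(Y,y)$ such that all of the modules $H^0(\hat X,\mathcal L_i)$ are completions of $\mathcal O_{Y,y}$-modules. This condition is inherited by $(Y',y')$.

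These $\mathcal O_{Y,y}$-modules give line bundles on a punctured neighborhood of $y$, which extend to line bundles $\mathcal G_i$ on the smooth variety $X$. On $\hat X=X\times_Y\Spec(\hat R)$, the bundles $\mathcal G_i$ and $\mathcal L_i$ are isomorphic away from $E$, so they differ by a divisor supported on $E$. Hence $\tau r(\mathcal G_i)=\tau(h_i)$.
\end{proof}

Fix a point $o\in\HH$ which lies over no closed geodesic. Let $\alpha$ be a simple closed geodesic of $S$, of length $\ell(\alpha)$. Each lift $\tilde\alpha\subset\HH$ of $\alpha$ spans a rational plane, namely the orthogonal complement of the fixed line of an element of $\Gamma$. Let $\nu_{\tilde\alpha}\in M_{\RR}$ be the equation of this plane such that $|\nu_{\tilde\alpha}(x)|=\sinh{\rm dist}(x,\tilde\alpha)$ on $\HH$ and $\nu_{\tilde\alpha}(o)<0$. The locally finite sum
$$
h_{\alpha}=\sum_{\tilde\alpha}\max(0,\nu_{\tilde\alpha})
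$$
is a convex function in $\mathcal F$. Let $\mathcal W$ be the real vector space whose basis is the set of simple closed geodesics. For $w=\sum w_{\alpha}\alpha\in\mathcal W$, define $h_w$ and $\ell(w)$ by linearity, and set $\tau(w)=\tau(h_w)$. We write $w\ge 0$ if all $w_{\alpha}\ge 0$.

The $\Gamma$-module $M_{\RR}$ is the adjoint representation. So $H$ is the tangent space at $S$ to Teichm\"uller space, and $\tau(\alpha)$ is, up to a fixed scalar, the infinitesimal Fenchel--Nielsen twist along $\alpha$. We will use three classical theorems. Let $\ell_{\alpha}$ be the length of $\alpha$ as a function on Teichm\"uller space, and let $\mathcal{ML}$ be the space of measured geodesic laminations of $S$.

\begin{enumerate}
\item[(T1)] There is a linear isomorphism from $H$ to the cotangent space of Teichm\"uller space at $S$ which takes $\tau(\alpha)$ to $d\ell_{\alpha}$ for all $\alpha$ (Wolpert \cite{W}; see also \cite{Go}).
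\item[(T2)] The map $\tau$, restricted to positive combinations of disjoint simple closed geodesics, extends to a homeomorphism $\mathcal{ML}\rightarrow H$. The length $\ell$ extends continuously to $\mathcal{ML}$ (Kerckhoff \cite{Ke}; see also \cite{M}).
\item[(T3)] The positive multiples of nonseparating simple closed geodesics are dense in $\mathcal{ML}$. This follows from Thurston's theorem that the mapping class group acts minimally on the projectivization of $\mathcal{ML}$ \cite{FLP}.
\end{enumerate}

At a point $p$ where two given geodesics cross, $\theta_p\in(0,\pi)$ denotes the angle between them. A quantity depending on $n\in\ZZ$ is \emph{negligible} if it is $O(e^{-c|n|})$ for some $c>0$.

\begin{Proposition}\label{Twist} Suppose that $\gamma$ is a nonseparating simple closed geodesic. Then there exist simple closed geodesics $\delta$ and $\beta_n$, for $n\in\ZZ$, with the following properties. Set $k_n=\beta_n-|n|\gamma\in\mathcal W$.
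\begin{enumerate}
\item[1)] $\delta$ is disjoint from $\gamma$ and from all $\beta_n$. For $m\ne n$, $\beta_m$ and $\beta_n$ meet in $|m-n|$ points. $\beta_n$ meets $\gamma$ in one point, and the sine of the angle there is negligible.
\item[2)] $\ell(k_n)$ and $\tau(k_n)$ are bounded.
\item[3)] There are numbers $t_n>0$ with $t_n\rightarrow 1$ as $|n|\rightarrow\infty$, bounded numbers $a_n,b_n$ and negligible numbers $e_n$ such that for $n>0$,
$$
\tau(t_nk_n+t_{-n}k_{-n})=\tau(a_n\gamma+b_n\delta+e_n\beta_0).
$$
\item[4)] There is $c_0>0$ such that for $n\gg 0$, $\sin\theta_p\ge c_0$ for some $p\in\beta_n\cap\beta_{-n}$.
\end{enumerate}
\end{Proposition}

\begin{proof} Choose a simple closed geodesic $\beta_0$ meeting $\gamma$ once. The two curves fill a one holed torus, with geodesic boundary $\delta$. Lift the corresponding generators of its fundamental group to matrices of positive trace in $SL_2(\RR)$, in the form
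$$
g=\begin{pmatrix}e^{\ell_{\gamma}/2}&0\\0&e^{-\ell_{\gamma}/2}\end{pmatrix},\qquad
g'=\begin{pmatrix}m_{11}&m_{12}\\m_{21}&m_{22}\end{pmatrix}.
$$
Their axes cross, so $m_{12}m_{21}>0$, and hence $m_{11},m_{22}>0$. Let $\beta_n$ be the geodesic of $g^ng'$, which is obtained from $\beta_0$ by $n$ Dehn twists along $\gamma$. The numbers of intersection points in 1) are the usual intersection numbers on a one holed torus. We have
\begin{equation}\label{eqTr}
z_n:=2\cosh(\ell_{\beta_n}/2)=m_{11}e^{n\ell_{\gamma}/2}+m_{22}e^{-n\ell_{\gamma}/2}.
\end{equation}
Here $m_{11}$ and $m_{22}$ are smooth functions on Teichm\"uller space. So $\ell_{\beta_n}-|n|\ell_{\gamma}$ and its differential at $S$ are bounded, and 2) follows from (T1).

Computing fixed points, we see that the axis of $g^ng'$ meets the imaginary axis at an angle with sine $\sqrt{m_{12}m_{21}}/\sinh(\ell_{\beta_n}/2)$, which is negligible. This completes the proof of 1). The fixed points of $g^ng'$ tend to $\infty$ and $-m_{12}/m_{11}$ as $n\rightarrow+\infty$, and to $0$ and $-m_{22}/m_{21}$ as $n\rightarrow-\infty$. The two limiting geodesics cross, since $0<m_{12}m_{21}<m_{11}m_{22}$. This proves 4).

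The trace of the commutator of $g$ and $g'$ is
$$
2-4m_{12}m_{21}\sinh^2(\ell_{\gamma}/2)=-2\cosh(\ell_{\delta}/2).
$$
Thus $\psi=m_{11}m_{22}=1+m_{12}m_{21}$ is a smooth function of $\ell_{\gamma}$ and $\ell_{\delta}$. By (\ref{eqTr}),
$$
z_nz_{-n}=4\psi\sinh^2(n\ell_{\gamma}/2)+z_0^2.
$$
Set $t_n=\tanh(\ell(\beta_n)/2)$, so that $1-t_n$ is negligible. Applying $2\,d\log$ at $S$ gives, for $n>0$,
$$
t_n\,d\ell_{\beta_n}+t_{-n}\,d\ell_{\beta_{-n}}=2n\,d\ell_{\gamma}+2\,d\log\psi+\omega_n,
$$
where $\omega_n$ is a combination of $d\ell_{\gamma}$, $d\ell_{\delta}$ and $d\ell_{\beta_0}$ with negligible coefficients. Now 3) follows from (T1).
\end{proof}

We also need the following standard consequence of Fujita's theorem.

\begin{Proposition}\label{Fuj} Suppose that $P$ is a nef and big class and $Z$ is an effective class on a smooth projective threefold. Then
$$
P^3\le\vol(P+Z)\le \frac{(P^3+P^2\cdot Z)^3}{(P^3)^2}.
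$$
\end{Proposition}

\begin{proof} The first inequality is clear. Let $B$ be a big rational class. By Fujita's theorem (\cite{F}, Theorem 11.4.4 \cite{L}), some birational pullback of $B$ is the sum of an effective class and an ample class $A$ with $A^3$ arbitrarily close to $\vol(B)$. By the Hodge type inequality (Theorem 1.6.1 \cite{L}), $(B\cdot P^2)^3\ge (A\cdot P^2)^3\ge A^3(P^3)^2$. Thus $\vol(B)(P^3)^2\le(B\cdot P^2)^3$. By continuity this holds for $B=P+Z$.
\end{proof}

\section{The volume function}

Let notation be as in Section \ref{Prep}, and suppose that $\tau r:N^1(X)\rightarrow H$ is onto. Choose a linear section $s:H\rightarrow N^1(X)$ of $\tau r$, and a norm on $H$. For $w\in\mathcal W$, there is a unique $u_w\in\mathcal F_0$ such that the class
$$
L(w)=s(\tau(w))+Z(u_w)\in\mathbf N
$$
satisfies $r(L(w))=h_w$. Both $u_w$ and $L(w)$ are linear in $w$.

\begin{Proposition}\label{Int} There exist positive constants $K$ and $\kappa$ with the following properties.
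\begin{enumerate}
\item[1)] For every simple closed geodesic $\alpha$, we have $|\tau(\alpha)|\le K\ell(\alpha)$ and $|u_{\alpha}|\le K\ell(\alpha)\phi$.
\item[2)] Suppose that $u\in\mathcal F_0$, and that $D,D'\in\mathbf N$ satisfy $r(D)=h_w$ and $r(D')=h_{w'}$. Then
\begin{equation}\label{eqInt}
Z(u)\cdot D\cdot D'=\kappa\sum_{\alpha\ne\beta}w_{\alpha}w'_{\beta}\sum_{p\in\alpha\cap\beta}u(p)\sin\theta_p.
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof} We begin with 1). Let $\Delta_0\subset\HH$ be a closed disc which maps onto $S$. Let $\Delta$ be a closed disc centered at $o$ which contains $\Delta_0$, and contains $g^{-1}\Delta_0$ for all $g$ in a finite set of generators of $\Gamma$. A lift of $\alpha$ which meets $\Delta$ has an arc of length $2$ in the $1$-neighborhood of $\Delta$, and this neighborhood maps to $S$ with bounded multiplicity. So $O(\ell(\alpha))$ lifts meet $\Delta$. The other lifts contribute zero to $h_{\alpha}$ on $\Delta$, and thus $h_{\alpha}=O(\ell(\alpha))$ on $\Delta$.

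It follows that the cocycle of $h_{\alpha}$ has norm $O(\ell(\alpha))$ in the finite dimensional space of cocycles. This bounds $\tau(\alpha)$. The function $h_{\alpha}-u_{\alpha}$ is the unique representative of $r(s(\tau(\alpha)))$ which has this cocycle. It depends linearly on the cocycle, so it is $O(\ell(\alpha))$ on $\Delta_0$. As $u_{\alpha}$ and $\phi$ are invariant and homogeneous, 1) follows.

We turn to 2). On a sufficiently fine fan, the left side of (\ref{eqInt}) is
$$
\sum_v u(v)\,(D|E_v)\cdot(D'|E_v).
$$
This depends bilinearly on $r(D)$ and $r(D')$, so we may assume that $w=\alpha$ and $w'=\beta$ are geodesics. The class $D|E_v$ is zero unless the ray of $v$ meets a lift $\tilde\alpha$. In that case it is the nef toric class whose polygon is the segment $[0,\nu_{\tilde\alpha}]\subset v^{\perp}$. The same holds for $D'$. The intersection number of two such classes is the area $a$ of the parallelogram spanned by $\nu_{\tilde\alpha}$ and $\nu_{\tilde\beta}$, measured in the lattice $M\cap v^{\perp}$. It is zero if $\alpha=\beta$.

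Otherwise, let $p\in\HH$ be the point on the ray of $v$. Under the isomorphism $\bigwedge^2M\cong N$ we have $\nu_{\tilde\alpha}\wedge\nu_{\tilde\beta}=\pm av$. The Lorentzian cross product of the two unit normals is $\pm(\sin\theta_p)p$. Hence $av=\kappa(\sin\theta_p)p$, where $\kappa>0$ is a constant comparing the volume forms of $N$ and of $q$. So $a\,u(v)=\kappa\,u(p)\sin\theta_p$.
\end{proof}

We now define the open set $\Omega$. For $A\in N^1(X)$ in the kernel of $\tau r$, write $r(A)=-\phi_A$ with $\phi_A\in\mathcal F_0$. By (\ref{eqA0}), there exist an open neighborhood $O$ of $A_0$ in this kernel and a number $0<\rho\le 1/(2K)$ with two properties: $\phi/2\le\phi_A\le 3\phi/2$ for $A\in O$, and the classes $A+s(\xi)$ with $A\in O$ and $|\xi|\le K\rho$ lie in a compact subset of the ample cone.

Let $\Omega_H\subset H$ be the image of the set of measured laminations of length less than $\rho$. It is open by (T2), and lies in the ball $|\xi|\le K\rho$ by (T3) and Proposition \ref{Int}. Set
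$$
B_A(\xi)=A+s(\xi)+2Z(\phi),\qquad \Omega=\{B_A(\xi)\mid A\in O,\ \xi\in\Omega_H\}.
$$
Then $\Omega$ is a nonempty open subset of the big cone of $X$. For $w\in\mathcal W$, set
$$
P_A(w)=A+Z(\phi_A)+L(w),\qquad
\iota(w)=\sum_{\alpha\ne\beta}w_{\alpha}w_{\beta}\sum_{p\in\alpha\cap\beta}\sin\theta_p.
$$

\begin{Proposition}\label{Zar} There exists a constant $K'$ with the following properties.
\begin{enumerate}
\item[1)] Suppose that $A\in O$, $w\ge 0$, $\ell(w)<\rho$ and $\iota(w)\le 1$. Then
$$
0\le\vol(B_A(\tau(w)))-P_A(w)^3\le K'\iota(w).
$$
\item[2)] For all simple closed geodesics $\alpha_1,\alpha_2,\alpha_3$,
$$
|L(\alpha_1)\cdot L(\alpha_2)\cdot L(\alpha_3)|\le K'\ell(\alpha_1)\ell(\alpha_2)\ell(\alpha_3).
$$
\end{enumerate}
Moreover, for $B\in\Omega$ and $t\ge 0$,
\begin{equation}\label{eqStable}
\vol(B+tZ(\phi))=\vol(B).
\end{equation}
\end{Proposition}

\begin{proof} Suppose that $w\ge 0$ and $\ell(w)<\rho$, and write $P=P_A(w)$, $B=B_A(\tau(w))$. By Proposition \ref{Int}, $|\tau(w)|\le K\rho$ and $|u_w|\le\phi/2$, so that $0\le\phi_A+u_w\le 2\phi$. We have
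$$
P=\big(A+s(\tau(w))\big)+Z(\phi_A+u_w),\qquad B-P=Z(2\phi-\phi_A-u_w).
$$
The first formula shows that $P$ has nonnegative degree on every curve which does not lie over $y$. It is nef on every component of the fiber over $y$, since $r(P)=h_w$ is convex. So $P$ is nef, and
$$
(A+s(\tau(w)))^3\le P^3\le\vol(B).
$$
In particular, $P^3$ lies between two positive constants which do not depend on $A$ or $w$. By (\ref{eqInt}), $P^2\cdot(B-P)=O(\iota(w))$. Now 1) follows from Proposition \ref{Fuj}.

We have just seen that the polynomial $P_A(\sum_ix_i\alpha_i/\ell(\alpha_i))^3$, of degree at most three, is bounded on the simplex $x_i\ge 0$, $\sum x_i<\rho$, independently of the $\alpha_i$. So its coefficients are bounded independently of the $\alpha_i$. The coefficient of $x_1x_2x_3$ gives 2).

If $w$ is a multiple of a single geodesic, then $P^2\cdot Z(u)=0$ for all $u\in\mathcal F_0$. Both sides of (\ref{eqStable}) then equal $P^3$, by Proposition \ref{Fuj}. Such classes $B$ are dense in $\Omega$ by (T2) and (T3), so (\ref{eqStable}) holds by continuity.
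\end{proof}

\begin{Theorem}\label{Main} Suppose that $X$ is a threefold as in Section \ref{Prep} such that $\tau r:N^1(X)\rightarrow H$ is onto. Then the volume is nowhere $C^3$ on the open subset $\Omega$ of the big cone of $X$.
\end{Theorem}

\begin{proof} Fix $A\in O$, and set $f(\xi)=\vol(B_A(\xi))$. Let $\gamma$ be a nonseparating simple closed geodesic, and let $\delta$, $\beta_n$ and $k_n$ be as in Proposition \ref{Twist}. Let
$$
w_0=\eta\gamma+\eta'\delta,\qquad\mbox{where }\eta>0,\ \eta'\ge 0\mbox{ and }\ell(w_0)<\rho.
$$
The points $\tau(w_0)$ are dense in $\Omega_H$, by (T2) and (T3). It thus suffices to show that $f$ is not $C^3$ on any neighborhood of $\tau(w_0)$. Suppose that it is. Let $Q$ be the Taylor polynomial of $f$ of order three at $\tau(w_0)$, and let $Q_3$ be its homogeneous part of degree three. Define a cubic form on $\mathcal W$ by
$$
J(w)=L(w)^3-Q_3(\tau(w)).
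$$

We first show that $J$ is small on the span of $\gamma$, $\delta$ and $k_n$. For $x=(x_1,x_2,x_3)\in[0,1]^3$, set
$$
w_n(x)=w_0+\frac{\eta}{|n|}(x_1\gamma+x_2\delta+x_3k_n).
$$
Then $w_n(x)\ge 0$. By Proposition \ref{Twist}, we have, uniformly in $x$, that $\ell(w_n(x))<\rho$ for $|n|\gg 0$, that $\tau(w_n(x))-\tau(w_0)=O(1/|n|)$, and that $\iota(w_n(x))$ is negligible. By 1) of Proposition \ref{Zar} and Taylor's theorem,
$$
P_A(w_n(x))^3-Q(\tau(w_n(x)))=o(|n|^{-3})
$$
uniformly on $[0,1]^3$. The left side is a polynomial in $x$ of degree at most three, so all of its coefficients are $o(|n|^{-3})$. Its part of degree three is $(\eta/|n|)^3J(x_1\gamma+x_2\delta+x_3k_n)$. Hence
\begin{equation}\label{eqJ}
J(x_1\gamma+x_2\delta+x_3k_n)\rightarrow 0\quad\mbox{as }n\rightarrow\pm\infty,
\end{equation}
uniformly for $x$ in any bounded subset of $\RR^3$.

We next compare the two directions of twisting. For $n>0$, set
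$$
w^+=t_nk_n,\qquad w^-=-t_{-n}k_{-n}+a_n\gamma+b_n\delta+e_n\beta_0,
$$
so that $\tau(w^+)=\tau(w^-)$. By (\ref{eqJ}), $J(w^+)$ and $J(w^--e_n\beta_0)$ tend to zero. The difference $J(w^-)-J(w^--e_n\beta_0)$ is negligible, by 2) of Proposition \ref{Zar} and 2) of Proposition \ref{Twist}. Thus
\begin{equation}\label{eqZero}
L(w^+)^3-L(w^-)^3=J(w^+)-J(w^-)\rightarrow 0.
\end{equation}

We now compute this difference directly. Let $w=w^+-w^-$ and $u=u_w$. Since $\tau(w)=0$, we have $L(w^+)-L(w^-)=Z(u)$, and $u-h_w$ is linear. By 1) of Proposition \ref{Int}, $u=O(n)$ on $S$. Expand
$$
L(w^+)^3-L(w^-)^3=Z(u)\cdot\left(L(w^+)^2+L(w^+)\cdot L(w^-)+L(w^-)^2\right)
$$
by (\ref{eqInt}). The geodesic $\delta$ meets none of the others. The terms involving $\beta_0$ have the negligible factor $e_n$. The terms from $\gamma\cap\beta_{\pm n}$ have a negligible sine. All other factors, and the numbers of terms, grow polynomially in $n$. Hence
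\begin{equation}\label{eqDiff}
L(w^+)^3-L(w^-)^3=-\kappa\, t_nt_{-n}\sum_{p\in\beta_n\cap\beta_{-n}}u(p)\sin\theta_p+o(1).
\end{equation}

To find $u(p)$, restrict $u$ to a lift of $\beta_n$, parametrized by arc length $\sigma$. The restriction of a linear function to a geodesic is equal to its own second derivative. The derivative of $\max(0,\nu_{\tilde\alpha})$ jumps by the sine of the angle at which $\tilde\alpha$ is crossed. Since $\beta_n$ is simple and disjoint from $\delta$, the distribution $u''-u$ is thus a sum of point masses $c_j\sin\theta_j$ at the parameters $\sigma_j$ where we cross a lift of $\beta_{-n}$, $\gamma$ or $\beta_0$. Here $c_j$ is the coefficient in $w$ of the geodesic crossed, and $\theta_j$ is the angle. As $u$ is periodic,
$$
u(\sigma)=-\frac12\sum_jc_j\sin\theta_j\,e^{-|\sigma-\sigma_j|}.
$$
In each period there is one crossing with $\gamma$, which has $c_j=O(n)$ and negligible sine, and there are $n$ crossings with $\beta_0$, which have $c_j=-e_n$. The period $\ell(\beta_n)$ tends to infinity, so the total contribution of these crossings is negligible, uniformly in $\sigma$. Every crossing with $\beta_{-n}$ has $c_j=t_{-n}>0$. Keeping only the term at $p$ itself, we obtain
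$$
-u(p)\ge\frac{t_{-n}}{2}\sin\theta_p-e_n'
$$
for each of the $2n$ points $p\in\beta_n\cap\beta_{-n}$, where $e_n'\ge 0$ is negligible. By (\ref{eqDiff}) and 4) of Proposition \ref{Twist},
$$
\liminf_{n\rightarrow\infty}\left(L(w^+)^3-L(w^-)^3\right)\ge\frac{\kappa c_0^2}{2}>0.
$$
This contradicts (\ref{eqZero}).
\end{proof}

\begin{Remark} For $d>3$, the volume on $X\times\PP^{d-3}$ of the class with components $D\in N^1(X)$ and $t>0$ is $\binom{d}{3}t^{d-3}\vol(D)$. It is nowhere $C^3$ on $\Omega\times\RR_{>0}$. Together with \cite{BKS}, this proves Corollary \ref{CorInt}. We do not know if the volume is always $C^2$ on a dense open set.
\end{Remark}

\begin{Corollary}\label{Eps} Let $(Y,y)$ be as in Proposition \ref{Alg}, and let $R=\mathcal O_{Y,y}$. Then there exist ideals $I_1,\ldots,I_r$ of $R$ such that $\epsilon(I_1^{a_1}\cdots I_r^{a_r})$ extends to a continuous homogeneous function on $\RR^r_{>0}$ which is nowhere $C^3$.
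\end{Corollary}

\begin{proof} We follow the comparison of \cite{C}. Write $Z=Z(\phi)$. Choose a rational basis of $N^1(X)$ in a ball contained in $\Omega$. Multiply it by a positive integer $j$ to obtain classes $B_1,\ldots,B_r$ such that each $B_i-2jZ$ is the class of a very ample divisor $A_i$. Let $I_i$ be the $R$-submodule of the function field generated by $H^0(X,A_i)$. After moving $A_i$ in its linear equivalence class, $I_i$ is an ideal of $R$.

For positive integers $a_i$, set $I=\prod I_i^{a_i}$ and $A=\sum a_iA_i$. Let $X_R=X\times_Y\Spec(R)$. The generators of $I$ embed $X_R$ in a projective space over $R$, so $I^k=H^0(X_R,kA)$ for $k\gg 0$. Since $R$ is normal and $X_R\setminus E$ is its punctured spectrum, $(I^k)^{\rm sat}=H^0(X_R\setminus E,kA)$. By Swanson's theorem \cite{S}, for every sufficiently large integer $t$ we have $\mathfrak m^{kt}(I^k)^{\rm sat}\subset I^k$ for all $k$. As $\mathfrak a\mathcal O_X=\mathcal O_X(-Z)$, we get
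$$
(I^k)^{\rm sat}=H^0(X_R,k(A+tZ)).
$$
The quotient $\mathcal O_X(k(A+tZ))/\mathcal O_X(kA)$ is supported on $E$. Computing its sections on $X_R$ and on $X$, we have by Serre vanishing that
$$
\lambda((I^k)^{\rm sat}/I^k)=h^0(X,k(A+tZ))-h^0(X,kA)
$$
for $k\gg 0$. Take $t\ge 2j\sum a_i$. By (\ref{eqStable}) and homogeneity,
$$
\epsilon(I)=\vol\left(\sum a_iB_i\right)-\left(\sum a_iA_i\right)^3.
$$
The corollary now follows from Theorem \ref{Main}.
\end{proof}

\section{Extension to all birational classes of dimension $\ge 4$}\label{Exts}

Here we prove Theorem \ref{BirInt}. Say that a smooth projective variety has property $(N_m)$ if its volume is nowhere $C^m$ on some nonempty open subset of its big cone.

Suppose that $\mu:W'\rightarrow W$ is a birational morphism of smooth projective varieties, with exceptional prime divisors $F_i$. Then $N^1(W')=\mu^*N^1(W)\oplus\bigoplus\RR F_i$, and $\vol(\mu^*D+\sum c_iF_i)=\vol(D)$ when all $c_i>0$. So $(N_m)$ passes from $W$ to $W'$.

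The next proposition is a form of Grauert's criterion \cite{Gr} for linearizing a formal neighborhood. We include a proof.

\begin{Proposition}\label{Split} Suppose that $W$ is a smooth prime divisor on a smooth projective variety $X$, with ideal sheaf $\mathcal I$ and conormal bundle $\mathcal N$. Suppose that $H^1(W,\mathcal N^j)=H^1(W,T_W\otimes\mathcal N^j)=0$ for all $j\ge 1$. Then for every line bundle $\mathcal L$ on $X$ and every $n\ge 1$,
$$
h^0(X,\mathcal L/\mathcal I^n\mathcal L)=\sum_{j=0}^{n-1}h^0(W,\mathcal L\otimes\mathcal N^j).
$$
\end{Proposition}

\begin{proof} Let $\mathcal D$ be the sheaf of differential operators of order at most one on $\mathcal L$ whose symbol is tangent to $W$. Choose a local trivialization of $\mathcal L$ and coordinates $z,x_1,x_2,\ldots$ with $W=\{z=0\}$. Then $\mathcal D$ is free with basis $1$, $z\partial_z$, $\partial_{x_i}$. The restriction $\mathcal D|W$ has a filtration with quotients $\mathcal O_W$, $\mathcal O_W$ and $T_W$, and it acts faithfully on $\bigoplus_j\mathcal I^j\mathcal L/\mathcal I^{j+1}\mathcal L$. The local sections $z\partial_z$ act as multiplication by $j$ on the $j$-th summand, so they patch to a global section of $\mathcal D|W$.

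Since $H^1(W,\mathcal D\otimes\mathcal N^j)=0$ for $j\ge 1$, this section lifts to $\mathcal D/\mathcal I^n\mathcal D$. The lift acts on $\mathcal L/\mathcal I^n\mathcal L$, with the distinct eigenvalues $0,\ldots,n-1$ on the successive quotients of the $\mathcal I$-adic filtration. Its eigensheaves split this filtration as sheaves of vector spaces.
\end{proof}

\begin{Proposition}\label{Up} Suppose that $W$ is a smooth prime divisor on a smooth projective variety $V$ of dimension $d\ge 3$, and that $W$ has $(N_m)$. Then there is a sequence of blow ups with smooth centers $X\rightarrow V$ such that $X$ has $(N_{m+1})$.
\end{Proposition}

\begin{proof} Blowing up $V$ along a smooth divisor of $W$ does not change $W$, and adds the class of that divisor to the image of the restriction map. So we may assume that $N^1(V)\rightarrow N^1(W)$ is onto.

By Serre vanishing, there is a very ample divisor $\Theta$ on $V$ such that $\Theta+W$ is very ample and $\mathcal N=\mathcal O_W(\Theta)$ satisfies the vanishing conditions of Proposition \ref{Split}. Let $G\in|\Theta+W|$ be general, and let $\mu:X\rightarrow V$ be the blow up of $G\cap W$. Denote the strict transforms again by $G$ and $W$. They are disjoint, and $G\sim\mu^*\Theta+W$. Thus $W$ has conormal bundle $\mathcal N$ in $X$, the system $|G|$ is base point free, and $G$ has positive degree on every curve not contained in $W$.

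Let $\mathcal U$ be the open cone of big classes $A+tW$ with $A$ ample and $t>0$. We claim that $\mathcal U$ maps onto $N^1(W)$. Given $D\in N^1(X)$, the class $(D-tW)|W$ is ample for $t\gg 0$. So $D-tW$ is relatively ample for the morphism defined by $|G|$, and $D+cG\in\mathcal U$ for $c\gg 0$. Since $G|W=0$, the claim follows.

Suppose that $A$ is an ample divisor and $t$ is a positive integer. By Serre vanishing and Proposition \ref{Split},
$$
h^0(X,k(A+tW))=h^0(X,kA)+\sum_{j=1}^{kt}h^0(W,(kA+jW)|W)
$$
for $k\gg 0$. The summands are nonincreasing in $j$, as $\mathcal N$ is very ample. Fix $b\ge 1$, let $k$ run over the multiples of $b$, and divide the sum into blocks of length $k/b$. In the limit, we obtain the lower and upper Riemann sums of mesh $1/b$ as bounds. Letting $b\rightarrow\infty$ gives
$$
\vol_X(A+tW)=A^d+d\int_0^t\vol_W((A+\sigma W)|W)\,d\sigma.
$$
By homogeneity and continuity, this holds for all real ample $A$ and $t>0$. So the derivative of $\vol_X$ at $B\in\mathcal U$ in the direction $W$ is $d\cdot\vol_W(B|W)$. As restriction is a linear surjection, if $\vol_X$ is $C^{m+1}$ near $B$ then $\vol_W$ is $C^m$ near $B|W$. Thus $\vol_X$ is nowhere $C^{m+1}$ on the preimage in $\mathcal U$ of an open set on which $\vol_W$ is nowhere $C^m$.
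\end{proof}

\begin{Theorem} Suppose that $V$ is a smooth projective variety of dimension $d\ge 4$. Then there is a sequence of blow ups with smooth centers $X\rightarrow V$ such that $X$ has $(N_d)$.
\end{Theorem}

\begin{proof} First suppose that $d=4$. Let $(Y,y)$ be as in Proposition \ref{Alg}. By general projection, choose a finite morphism $Y\rightarrow\PP^4$ which is birational onto a hypersurface, and a finite surjection $V\rightarrow\PP^4$ which is \'etale over the image of $y$. Let $y'$ be a point of $Y\times_{\PP^4}V$ over $y$, and let $Y'$ be the normalization of the component through $y'$. Then $Y'\rightarrow Y$ is \'etale at $y'$, and $Y'$ maps birationally onto a prime divisor of $V$.

By Proposition \ref{Alg} and Theorem \ref{Main}, $Y'$ has a resolution $X'$ with $(N_3)$. By embedded resolution and resolution of indeterminacy, we can blow up $V$ along smooth centers so that the strict transform $W$ of this divisor is smooth and dominates $X'$. Then $W$ has $(N_3)$, and Proposition \ref{Up} applies.

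Now suppose that $d>4$. Blow up a point of $V$, with exceptional divisor $\PP^{d-1}$. By induction, there is a sequence of blow ups with smooth centers $W\rightarrow\PP^{d-1}$ such that $W$ has $(N_{d-1})$. Blow up the same centers in the ambient variety. The strict transform of $\PP^{d-1}$ is $W$, and we conclude by Proposition \ref{Up}.
\end{proof}

\end{document}
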